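\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F_2}
\newcommand{\Had}{\mathsf H}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\ket}[1]{|#1\rangle}

\title{Quantum Fault Tolerance with Constant Space Overhead\\ and Sublogarithmic Time Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use quantum LDPC codes with transversal \(CCZ\) gates to bring the overhead of fault-tolerant quantum computation below a logarithmic factor. Consider a circuit of width \(W\) and depth \(D\), a target error \(\varepsilon\), and put \(N=WD/\varepsilon\). Under a mild lower bound on \(W\), we simulate the circuit under local stochastic noise of constant rate with \(O(W)\) qubits and time overhead
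\[
        O\!\left(\frac{\log N}{\log\log\log N}\right).
\]
The circuit may have arbitrary connectivity, and the bound includes the time spent on classical processing. The best previous bound was \(O(\log N)\). For geometrically local circuits, and with classical processing time not counted, we obtain time overhead \(O(\log^*N)\).

Our main technical step permutes logical qubits faster than any network of addressable transversal gates can. We apply small permutations inside code blocks that are too short to be reliable, and we locate the failures with parity checks that depend on the permutations. The multiplicative structure behind transversal \(CCZ\) allows these checks to be computed reliably in constant time.
\end{abstract}

\section{Introduction}
Codes with transversal non-Clifford gates and low-weight checks are sought in order to make fault tolerance cheap. Algebraic constructions give asymptotically good codes with transversal \(CCZ\), but with dense checks \cite{GG24}. Elishco and Tamo obtained sublinear checks on one side within this framework, and asked for linear distances and low-weight checks on both sides \cite{ET26}. Codes with bounded check weight were improved in \cite{GTZ26}, and Li, Li, Han, and Liu constructed good qLDPC codes with linearly many transversal logical \(CCZ\) gates \cite{LLHL26}. We can therefore return to the underlying question: how small can the overhead of fault tolerance be?

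Let \(N=WD/\varepsilon\), where \(W\) and \(D\) are the width and depth of a circuit and \(\varepsilon\) is the target error. The threshold theorem gives overhead polylogarithmic in \(N\) \cite{AB97}. Gottesman showed that the space overhead can be constant \cite{Got14,FGL18}. With constant space overhead, the time overhead was then reduced to quasi-polylogarithmic \cite{YK24}, to polylogarithmic \cite{TKY26}, and to \((\log N)^{1+o(1)}\) \cite{NP25}. Han and Liu reached \(O(\log N)\) \cite{HL26}, which matches the overhead of von Neumann's method for classical circuits \cite{vN56}. To our knowledge, no scheme for general circuits had spacetime overhead \(o(\log N)\), even with instantaneous classical processing. We give such a scheme.

\paragraph{Beyond the Logarithmic Barrier.}
A counting argument shows why better transversal gates are not enough by themselves. Let \(N\) be polynomial in \(W\). A block needs \(\Omega(\log W)\) qubits to be reliable. Suppose that a time step wires such blocks into groups of bounded size and applies to each group an operation specified by \(O(1)\) bits per qubit, such as an addressable transversal gate. There are only \(2^{O(W)}\) such steps, while there are \(W!\) permutations of the logical qubits. Bringing together the operands of an arbitrary layer of gates in this way takes \(\Omega(\log W)\) steps.

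We avoid this obstruction by also using blocks of length about \(\sqrt{\log W}\). There are few possible operations on such blocks, so their resource states can be mass-produced. Each short block can then undergo its own permutation at constant cost per qubit. Many short blocks will fail, and the parity checks that locate the failures depend on the permutations. These checks must themselves be computed without error.

This is where transversal \(CCZ\) enters, although the operation being implemented is a Clifford operation. We encode the check ancillas in the first code of a \(CCZ\) triple, the data in the second, and the \emph{classical description of the checks} in the third. The computation then splits into one small task for each code coordinate. Each task runs in a short block, and the distance of the codes corrects the tasks that fail. The sparsity of the stabilizers keeps the cost of encoding constant.

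\paragraph{Main Contributions.}
Our results assume \(\log N\le 2^{(\log W)^{1/3}}\), which holds whenever \(D\) and \(1/\varepsilon\) are at most quasi-polynomial in \(W\). As in \cite{Got14,NP25,HL26}, the physical connectivity is unrestricted and classical computation is noiseless.

First, every circuit can be simulated with \(O(W)\) qubits in time
\[
        O\!\left(D\,\frac{\log N}{\log\log\log N}\right),
\]
including the depth of all classical processing (Theorem~\ref{thm:main}).

Second, suppose that classical processing time is not counted, as in \cite{Got14}. Then a circuit on a lattice of fixed dimension, with gates of range \(R\), can be simulated with \(O(W)\) qubits in depth
\[
        O\!\left(D\left(\log^*N+\frac{\log R}{\log\log\log W}\right)\right)
\]
(Theorem~\ref{thm:local}). For geometrically local circuits the spacetime overhead is thus \(O(\log^*N)\).

We use the codes of \cite{LLHL26} and the decoders of \cite{HL26} as black boxes. Several other ingredients have earlier sources. Identical Clifford operations on many blocks were batched in \cite{Xu25}, and our preparation of resource states is closely related to the constant-overhead injection of Golowich and Guruswami \cite{GG26}. We need a stronger guarantee on the output noise than theirs, so we give a separate proof. In secure computation, Bene\v{s} networks were applied to encoded data in \cite{DIK10}, and different linear maps were packed into a multiplicative code in \cite{GPS22}. Placing controlled Pauli checks on both sides of a noisy operation is a known method of error detection \cite{GSSS23}.

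\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model and states the results on codes that we use. Section~\ref{sec:linear} implements linear maps on encoded data in constant time. Section~\ref{sec:routing} proves the routing theorem, and Section~\ref{sec:universal} derives the two simulation theorems. Section~\ref{sec:discussion} lists open problems. Appendix~\ref{app:factory} constructs the resource states.

\section{Preliminaries}
\label{sec:prelim}

All vector spaces are over \(\F\), logarithms are binary, \(|x|\) is the Hamming weight, and \(x*y\) is the coordinatewise product. We put \(N=WD/\varepsilon\) and \(\lambda=\log N\), where \(0<\varepsilon<1\). Throughout, \(W\) is sufficiently large and
\begin{equation}
        \lambda\le 2^{(\log W)^{1/3}}.
        \label{eq:regime}
\end{equation}
In particular \(2^{O(\log^2\lambda)}=W^{o(1)}\).

\subsection{Circuits and noise}

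An \emph{ideal circuit} starts with \(W\) qubits in \(\ket0\), applies \(D\) layers of gates, and measures all qubits. Its gates are \(X\), the Hadamard gate \(\Had\), \(CNOT\), and \(CCZ\). This set is universal \cite{Shi03}. The circuit has \emph{range \(R\) in dimension \(\Delta\)} if its qubits are the points of a cube in \(\mathbb Z^\Delta\) and the operands of every gate are within \(\ell_\infty\)-distance \(R\). Every circuit has range \(W\) in dimension one.

A \emph{physical circuit} consists of these gates, Pauli gates, preparations of \(\ket0\) and \(\ket+\), single-qubit \(X\)- and \(Z\)-measurements, and idle steps. Each of these is a \emph{location}. The measurement outcomes are processed by noiseless classical circuits of size \(N^{O(1)}\), with bounded fan-in and fan-out. In our constructions only Pauli gates depend on the outcomes.

A random set \(E\) is \emph{\(q\)-local} if \(\Pr[T\subseteq E]\le q^{|T|}\) for every set \(T\). Under \emph{local stochastic noise of rate \(p\)}, the set \(F\) of faulty locations is \(p\)-local, and the faulty locations behave arbitrarily. We always take \(p\) below a sufficiently small constant.

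\begin{lemma}
\label{lem:local}
Let \(E\) be \(q\)-local, with \(q\le1\).
\begin{enumerate}[label=(\alph*)]
\item If \(E'\) is \(q\)-local, then \(E\cup E'\) is \(2\sqrt q\)-local.
\item Suppose that every element of \(E'\) has a cause in \(E\), that an element has at most \(a\) possible causes, and that a cause can affect at most \(c\) elements. Then \(E'\) is \(aq^{1/c}\)-local.
\item Fix disjoint sets of size at least \(t\), and let \(\theta\ge eq\). Those sets that have at least a \(\theta\)-fraction of their elements in \(E\) form an \((eq/\theta)^{\theta t}\)-local collection.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), if \(T\subseteq E\cup E'\), then one of the two sets contains \(\lceil|T|/2\rceil\) elements of \(T\), and there are at most \(2^{|T|}\) ways to choose the set and the elements. For (b), there are at most \(a^{|T|}\) ways to assign causes to \(T\), and each uses at least \(|T|/c\) distinct causes. For (c), choose \(j=\lceil\theta t'\rceil\) elements from each set of size \(t'\) and use \(\binom{t'}jq^j\le(eq/\theta)^j\).
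\end{proof}

\paragraph{Exceptional events and Pauli faults.}
We will exclude at most \(N^3\) \emph{exceptional events}, each of probability at most \(N^{-5}\). Every such probability is bounded by \(N^{O(1)}2^{-\Omega(n)}\), for a parameter \(n\) that we may take to be any large multiple of \(\lambda\). Statements about errors are understood to hold outside these events. Formally, an error set is declared empty when one of them occurs. An operation is \emph{reliable} if it is correct outside the exceptional events.

It is enough to analyze Pauli faults whose values depend arbitrarily on \(F\). Our error sets and exceptional events will be determined by the pattern of Pauli faults, and not by the measurement outcomes. If no exceptional event occurs, then for every record of outcomes the state before the final measurement is a linear combination of correctable Pauli errors applied to the encoded ideal state. Now choose for each \(F\) a pattern on \(F\) that causes an exceptional event, whenever there is one. The analysis of this noise shows that, with probability at least \(1-\varepsilon\), no pattern on \(F\) causes one. For such \(F\), expanding general faults in Pauli operators gives a state of the same form, and the decoded output has the ideal distribution.

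\subsection{CSS codes and sparse descriptions}

For a subspace \(V\subseteq\F^O\), let \(\ket V\) be the uniform superposition over \(V\). A \emph{description} of \(V\) of size \(S\) and weight \(w\) is a matrix \(H\) with \(S\) columns, whose rows and columns have weight at most \(w\), such that \(V=(\ker H)|_O\). All weights below are bounded by absolute constants. We call \(V\) \emph{sparse} if it has a description of size \(O(|O|)\). A linear map is sparse if its graph is sparse.

Descriptions can be combined by identifying variables and projecting. If \(V\) is sparse, then so is
\[
        V^\perp=\{v:(v,0)=H^{\mathsf T}u\text{ for some }u\}.
\]
The graph of an XOR circuit with \(S\) wires has a description of size \(O(S)\), since fan-out can be replaced by a chain of equal variables. We will use Lupanov's table method \cite{Lup56} in the following form.

\begin{lemma}
\label{lem:table}
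If \(2^s=O(b)\) and \(M\in\F^{b\times s}\), then the map \((y,x)\mapsto(y,x+My)\) is sparse.
\end{lemma}

\begin{proof}
Compute all \(2^s\) parities of \(y\), and add the appropriate one to each bit of \(x\).
\end{proof}

We write CSS codes as in \cite{ET26}: \(Q=\operatorname{CSS}(Q_X,Q_Z)\), where \(Q_X^\perp\subseteq Q_Z\subseteq\F^n\), with an encoding map \(\Enc_Z:\F^\kappa\to Q_Z/Q_X^\perp\). We identify the encoding with the subspace \(\Gamma=\{(z,a):z\in\Enc_Z(a)\}\). An encoding is \emph{good} if \(\Gamma\) is sparse and the code has distance \(\Omega(n)\). We fix \(\delta>0\) such that the decoders of all our good encodings correct \(\delta n\) errors.

\begin{lemma}
\label{lem:good}
A qLDPC code of linear distance has a good encoding, which remains good when some logical coordinates are fixed to zero. If \(\Gamma\) is good, then \(\Gamma^\perp\) is a good encoding of \(\operatorname{CSS}(Q_Z,Q_X)\), and transversal \(\Had\) applies logical Hadamard gates while changing the encoding from \(\Gamma\) to \(\Gamma^\perp\).
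\end{lemma}

\begin{proof}
Extend an information set \(I_0\) of \(Q_X^\perp\) to an information set \(I_0\sqcup I\) of \(Q_Z\). Every coset has a unique representative \(z'\) vanishing on \(I_0\), and we label the coset by \(z'|_I\). The conditions
\[
        z'\in Q_Z,\qquad z'|_{I_0}=0,\qquad z'|_I=a,\qquad z+z'\in Q_X^\perp
\]
give a description of size \(O(n)\), using the sparse checks of \(Q_Z\) and the sparse generators of \(Q_X^\perp\). Restricting the logical space does not decrease the distance \cite[Lemma~2.3]{ET26}. Finally, \(\ket\Gamma\) is the Choi state of the encoding, and Hadamard gates map it to \(\ket{\Gamma^\perp}\).
\end{proof}

\subsection{Transversal \texorpdfstring{\(CCZ\)}{CCZ}}

\begin{definition}
\label{def:ccz}
CSS codes \(Q^{(1)},Q^{(2)},Q^{(3)}\) of length \(n\) support transversal \(CCZ\) with \emph{yield} \(r\) if there is \(\beta\in\F^n\) such that the form
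\[
        \tau(z^{(1)},z^{(2)},z^{(3)})=\sum_{\alpha=1}^n\beta_\alpha z^{(1)}_\alpha z^{(2)}_\alpha z^{(3)}_\alpha,
        \qquad z^{(h)}\in Q_Z^{(h)},
\]
depends only on the logical cosets, and there are \(u^{(h)}_1,\ldots,u^{(h)}_r\in Q_Z^{(h)}\) for which \(\tau(u^{(1)}_i,u^{(2)}_j,u^{(3)}_l)=1\) exactly when \(i=j=l\).
\end{definition}

Codes of unequal lengths are brought to this form by adding qubits frozen in \(\ket0\). In both of the following families the ratio of consecutive lengths is bounded; see \cite[Section~3.4]{LLHL26} and \cite[Section~3.1]{HL26}.

\begin{theorem}[{\cite[Theorem~1.1]{LLHL26}}]
\label{thm:LLHL}
There is a family of triples of binary qLDPC codes of length \(n\) and distance \(\Omega(n)\) that support transversal \(CCZ\) with yield \(\Omega(n)\).
\end{theorem}

The decoders that we need were stated for an earlier version of this family, with polynomial yield. We therefore quote that version separately. Write \(\|e\|\) for the weight of an error modulo stabilizers.

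\begin{theorem}[{\cite[Section~3.1 and Lemma~3.1]{HL26}}]
\label{thm:HL}
There is a family of triples of binary qLDPC codes of length \(n\) and distance \(\Omega(n)\) that support transversal \(CCZ\) with yield \(n^{\Omega(1)}\), in which the first code has dimension \(\Omega(n)\). For each check matrix \(H\) of these codes, of either type:
\begin{enumerate}[label=(\roman*)]
\item a decoder of depth \(O(\log n)\) corrects \(\Omega(n)\) errors from the exact syndrome;
\item a decoder \(\mathcal D\) of constant depth satisfies \(\|e+\mathcal D(He+f)\|\le\frac12\|e\|+O(|f|)\) whenever \(\|e\|+|f|\) is at most a small constant times \(n\).
\end{enumerate}
\end{theorem}

\subsection{Expander codes}

Fix \(d=80\), and put \(\gamma(J)=2^{-86}J^{-3}\).

\begin{lemma}
\label{lem:expander}
Let \(J\) divide \(n\), and let \(\gamma=\gamma(J)\). There are \(d\) partitions of \([n]\) into parts of size \(J\) whose incidence matrix \(A\in\F^{(dn/J)\times n}\) has the following property: any \(t\le\gamma n\) columns meet at least \((d-2)t\) rows. Consequently, at least \((d-4)t\) rows meet exactly one of these columns, and a vector \(x\) with \(|x|\le\gamma n/4\) can be recovered from \(Ax\) in depth \(O(\log^2n)\).
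\end{lemma}

\begin{proof}
Choose the partitions at random, and reveal the \(dt\) rows of \(t\) given columns one at a time. Each repeats an earlier row with probability at most \(2tJ/n\). Hence the property fails for some set of size \(t\) with probability at most
\[
        (en/t)^t\,2^{dt}\,(2tJ/n)^{2t}\le(4J)^{-t}.
\]
These bounds sum to at most \(1/3\). The decoder is parallel bit flipping \cite{SS96}.
\end{proof}

We will only need \(n=O(\lambda J^{O(1)})\). All sets of size at most \(10\lambda/\log(4J)\) can then be tested in time \(N^{O(1)}\), and a larger set violates the property with probability \(O(N^{-10})\). Thus \(A\) can be found in randomized time \(N^{O(1)}\).

\section{Linear maps in constant time}
\label{sec:linear}

We perform both gates and error correction by teleportation. The following proposition supplies the resource states. It allows arbitrary correlations between the errors of different copies.

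\begin{proposition}[Mass production of resource states]
\label{prop:factory}
For all constants \(w\) and \(q>0\), there are a constant \(p_0>0\) and an integer \(B=2^{O(\log^2\lambda)}\) with the following property. Let \(V\) have a description of weight \(w\) and size \(S\le N\) that is block diagonal with blocks of size \(\lambda^{O(1)}\). Then, for \(p\le p_0\), a circuit of depth \(O(1)\) on \(O(BS)\) qubits prepares \(\ket V^{\otimes B}\) up to a Pauli error whose support in each single copy is \(q\)-local. Its only adaptive step is a final Pauli correction, computed in classical depth \((\log\lambda)^{O(1)}\).
\end{proposition}

\begin{proof}
See Appendix~\ref{app:factory}.
\end{proof}

A \emph{word} is a code block of length \(O(\lambda)\) with a good encoding. A bare qubit counts as a word of length one. Unless stated otherwise, a word uses the first code of Theorem~\ref{thm:HL}, restricted to the required number of logical qubits. We call the logical qubits of words \emph{data qubits}.

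Fix a sufficiently large power of two \(k=\Theta(\lambda)\). A word is \emph{long} if its length is at least \(k\). Data are normally stored in long words of \(k\) data qubits each. The words are grouped into \emph{zones}, each having between \(k\) and \(\lambda^{O(1)}\) data qubits. Since the connectivity is unrestricted, renaming whole words and regrouping them into new zones costs nothing.

We use four elementary operations:
\begin{enumerate}[label=(E\arabic*)]
\item Prepare states \(\ket V\) on \(O(W)\) qubits in total. Each \(V\) is sparse and occupies whole words of a single zone, and at most \(W^{1/4}\) different subspaces occur.
\item Apply transversal \(\Had\), \(CNOT\), or \(CCZ\) gates to words that support them.
\item Measure words qubit by qubit in the \(X\)- or \(Z\)-basis, and decode.
\item Apply logical Pauli operators.
\end{enumerate}
Together they give teleportation \cite{GC99,Kni05}. Let \(U\) be an invertible sparse linear map. Let \(\Gamma\) and \(\Gamma'\) be the direct sums of the encodings of some input words and of some output words. Prepare \(\ket V\) for
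\begin{equation}
        V=\{(z,z'):(z,a)\in\Gamma\text{ and }(z',Ua)\in\Gamma'\text{ for some }a\}.
        \label{eq:choi}
\end{equation}
A transversal Bell measurement of the input with the first half of \(\ket V\), followed by a logical Pauli correction, applies \(\ket a\mapsto\ket{Ua}\) and leaves the result in the output words. The physical errors of the input words are not passed on. The output may be divided into words differently from the input.

A \emph{gadget} is a sequence of \(O(1)\) elementary operations acting inside zones. It starts and ends with all data in long words, and it starts and ends by teleporting every word.

The \emph{error set} of a word is a set of positions containing the support of its error. A transversal gate replaces the error sets of the words involved by their union. A word of length \(n\) \emph{fails} if its error set has more than \(\delta n\) elements when it is measured. The logical outcome is computed by adding the decoder's correction and applying a fixed linear map. A failure is therefore equivalent to an error on the data qubits of that word just before the measurement.

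\begin{lemma}
\label{lem:gadget}
Fix \(q,\delta'>0\), and let \(p\) be sufficiently small. A gadget runs in depth \(O(1)\) on \(O(W)\) qubits. If its input words have errors of relative weight at most \(\delta/2\), then no long word fails, and its output words have Pauli errors of relative weight at most \(\delta'\). In each zone and for every \(b\ge1\), the failed words of length at least \(b\) form a \(q^b\)-local set.
\end{lemma}

\begin{proof}
Consider an operation (E1). Assign each zone at random to one of \(B\) classes. By Hoeffding's inequality, with high probability every class requests every subspace at most \(W^{1/2+o(1)}\) times more than the average over the classes. Fix such an assignment. Let \(V^*\) be a direct sum in which every subspace occurs as many times as any class requests it. It has a description of size
\[
        O(W/B)+W^{3/4+o(1)}=O(W/B).
\]
Apply Proposition~\ref{prop:factory} to \(V^*\), and give one copy to each class. This uses \(O(W)\) qubits, and all states of a zone come from the same copy.

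The errors created in a zone come from \(O(1)\) such copies and from \(O(1)\) layers of faults, and they spread through \(O(1)\) transversal gates. By Lemma~\ref{lem:local}(a,b), they form a \(q'\)-local set, where \(q'\) is as small as we wish. The input errors affect only the first teleportation, in which only long words are measured. All claims now follow from Lemma~\ref{lem:local}(c). For a long word, a violation is an exceptional event.
\end{proof}

An operation is \emph{uniform} if it is the same in all zones.

\begin{corollary}
\label{cor:ops}
Each of the following operations on data qubits can be performed by a gadget, provided that \(O(W)\) data qubits are involved.
\begin{enumerate}[label=(\alph*)]
\item Reliably: arbitrary Pauli gates, and uniform preparations, measurements, Hadamard gates, and invertible sparse linear maps. Likewise, uniformly encoding data qubits into further blocks with a good encoding of length \(O(\lambda)\), and decoding such blocks while correcting errors of relative weight \(\delta\).
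\item Unreliably: let every zone contain, in the same positions, disjoint sets of between \(b\) and \(2b\) data qubits, where \(b\le k\). Apply to each set its own invertible sparse linear map, taken from a list of at most \(W^{1/5}\) maps. In each zone, the result is correct up to errors on a \(2^{-b}\)-local collection of these sets.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), use \eqref{eq:choi} on whole zones, with long words only. Qubits that are to be measured or to receive \(\Had\) are first moved to words of their own. To encode with \(\Gamma\), teleport through \(\ket\Gamma\), whose qubits are now themselves data qubits. To decode, teleport through \(\ket\Gamma\) in the opposite direction. The Bell outcomes are then words of \(Q_Z\) and \(Q_X\) shifted by the errors, and we decode them by exhaustive search.

For (b), teleport each set into a word of length \(\Theta(b)\). Apply its map by a second teleportation, with a separate resource state for each set. Then teleport back to long words. Each set involves \(O(1)\) short words, whose failures affect only that set. Apply Lemma~\ref{lem:gadget}.
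\end{proof}

\section{Permuting logical qubits in sublogarithmic time}
\label{sec:routing}

Corollary~\ref{cor:ops} gives operations that are uniform and reliable, and operations that are nonuniform and unreliable. Our goal is to obtain operations that are nonuniform and reliable.

Let \(b\) be the largest power of two not exceeding \(\sqrt{\log W}\), and let \(s\) be the largest power of two with \(2^s\le b\). Then
\begin{equation}
        s=\Theta(\log\log W),\qquad 2^{sb}\le W^{1/5},\qquad \log\lambda=o(b).
        \label{eq:params}
\end{equation}

\subsection{A shared control from transversal \texorpdfstring{\(CCZ\)}{CCZ}}

The logical basis in Definition~\ref{def:ccz} need not give a sparse encoding. The next lemma removes this difficulty when all the logical gates share one control qubit.

\begin{lemma}
\label{lem:shared}
A triple from Theorem~\ref{thm:LLHL} with yield \(r\) has restrictions with good encodings \(\Gamma_1,\Gamma_2,\Gamma_3\), of \(1\), \(r\), and \(r\) logical qubits, such that
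\begin{equation}
        \tau(z^{(1)},z^{(2)},z^{(3)})=y\,\langle a,c\rangle
        \label{eq:shared}
\end{equation}
whenever \((z^{(1)},y)\in\Gamma_1\), \((z^{(2)},a)\in\Gamma_2\), and \((z^{(3)},c)\in\Gamma_3\).
\end{lemma}

\begin{proof}
Let \(u=\sum_iu_i^{(1)}\), and encode \(y\) by the coset of \(yu\). This encoding \(\Gamma_1\) is sparse, since \(y\mapsto yu\) is a fan-out.

The bilinear form \(\tau(u,\cdot,\cdot)\) has rank at least \(r\). In the logical bases of Lemma~\ref{lem:good}, its matrix has an invertible \(r\times r\) submatrix \(P\). Restrict the second and third codes to the corresponding logical coordinates, obtaining good encodings \(\Gamma_2\) and \(\Gamma_3'\). Define \(\Gamma_3\) by replacing each label \(c'\) of \(\Gamma_3'\) with \(c=Pc'\). Then \eqref{eq:shared} holds.

It remains to see that \(\Gamma_3\) is sparse. By \eqref{eq:shared}, the label \(c\) of \(z^{(3)}\) is characterized by the condition
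\[
        (\beta*u*z^{(3)},\,c)\in\Gamma_2^\perp .
\]
Combining descriptions of \(\Gamma_2^\perp\) and \(\Gamma_3'\) gives a description of \(\Gamma_3\) of linear size.
\end{proof}

\subsection{Reliable gates with arbitrary coefficients}

The gates in the next proposition carry \(s\) bits of description per data qubit. They therefore fall outside the counting argument of the introduction.

\begin{proposition}
\label{prop:dense}
Let every zone contain, in the same positions, disjoint pairs of registers \((y,x)\), where \(y\) has \(s\) data qubits and \(x\) has \(k\). Let each pair have its own matrix \(M\in\F^{s\times k}\). Then a gadget reliably applies to every pair the gate
\[
        \ket{y,x}\longmapsto(-1)^{\langle y,Mx\rangle}\ket{y,x}.
\]
\end{proposition}

\begin{proof}
Take a triple from Theorem~\ref{thm:LLHL} of length \(\nu=\Theta(\lambda/b)\), with a sufficiently large implied constant, so that its yield satisfies \(rb\ge k\). Pad \(x\) with zeros and split it into \(x^1,\ldots,x^b\in\F^r\). Split row \(i\) of \(M\) in the same way into \(c^{i,1},\ldots,c^{i,b}\).

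Using Corollary~\ref{cor:ops}(a), encode each \(y_i\) by \(\Gamma_1\) into a block \(\tilde y^i\), and each \(x^j\) by \(\Gamma_2\) into a block \(\tilde x^j\). This operation is uniform and uses \((s+b)\nu=O(k)\) data qubits per pair. Choose classical vectors \(\tilde c^{i,j}\) with \((\tilde c^{i,j},c^{i,j})\in\Gamma_3\). By \eqref{eq:shared}, every basis state in the encoded superposition satisfies
\[
        \langle y,Mx\rangle
        =\sum_{i,j}\tau(\tilde y^i,\tilde x^j,\tilde c^{i,j})
        =\sum_{\alpha=1}^{\nu}\ \sum_{i,j}\beta_\alpha\,\tilde c^{i,j}_\alpha\,\tilde y^i_\alpha\,\tilde x^j_\alpha .
\]
The required gate is thus a product of \(\nu\) gates, where gate \(\alpha\) acts on the \(s+b\) qubits in position \(\alpha\) of the blocks. After conjugation by Hadamard gates on all the blocks \(\tilde x^j\), gate \(\alpha\) becomes a linear map
\[
        (\tilde y_\alpha,\tilde x_\alpha)\longmapsto(\tilde y_\alpha,\ \tilde x_\alpha+M_\alpha\tilde y_\alpha),
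        \qquad M_\alpha\in\F^{b\times s}.
\]
This map is sparse by Lemma~\ref{lem:table}, and there are at most \(2^{sb}\le W^{1/5}\) such maps. We apply them by Corollary~\ref{cor:ops}(b).

A failure of gate \(\alpha\) corrupts only position \(\alpha\) of each block. By Lemma~\ref{lem:local}(c), more than \(\delta\nu\) of the gates fail with probability \(2^{-\Omega(b\nu)}\), so this is an exceptional event. Decoding the blocks by Corollary~\ref{cor:ops}(a) therefore removes all the errors.
\end{proof}

\subsection{Checking an unreliable layer}

Let \(U=U_1\otimes\cdots\otimes U_n\) be a unitary on \(n\) registers of equal size, and let \(A\) be as in Lemma~\ref{lem:expander}. For a row \(c\) of \(A\), viewed as a set of registers, let \(Z_{c,i}\) be the product of the \(Z\) gates on qubit \(i\) of all registers in \(c\). Define \(X_{c,i}\) in the same way. Call these operators the \emph{checks}, and fix an order on them.

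A \emph{checked execution} of \(U\) uses one ancilla in \(\ket+\) for each check \(P\). It applies the operators \(U^\dagger PU\) in order, each controlled by its ancilla. It then runs an unreliable implementation of \(U\), and applies the controlled operators \(P\) in the reverse order. Finally, it measures the ancillas in the \(X\)-basis.

\begin{lemma}
\label{lem:checked}
Suppose that the unreliable implementation applies \(EU\), where \(E\) is supported on at most \(\gamma n/4\) registers, and that the other steps are correct. Then a Pauli correction, computed from the outcomes in depth \(O(\log^2n)\), turns the checked execution into a scalar multiple of \(U\).
\end{lemma}

\begin{proof}
By linearity we may assume that \(E\) is a Pauli operator. Let \(P\) be the innermost check. If its ancilla is \(0\), the data undergo \(EU\). If it is \(1\), they undergo \(PEU\,U^\dagger PU=\pm EU\), where the sign records whether \(P\) commutes with \(E\). Hence the ancilla ends in \(\ket\pm\), and the data undergo \(EU\). The same argument now applies to the next check.

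For each \(i\), we thus learn \(Ax\) and \(Az\), where \(x,z\in\F^n\) are the \(X\)- and \(Z\)-parts of \(E\) on the \(i\)-th qubits of the registers. Lemma~\ref{lem:expander} recovers \(x\) and \(z\).
\end{proof}

\subsection{The routing theorem}

Suppose that the number of data qubits is a power of two of order \(W\). Give them binary addresses, in which \(\log k\) of the bits specify the position inside a word.

\begin{theorem}[Routing]
\label{thm:routing}
Let \(\pi\) be a permutation of the data qubits that changes only a fixed set of \(\ell\) address bits. Then \(\pi\) can be applied reliably by
\[
        O\!\left(1+\frac{\ell}{\log\log\log W}\right)
\]
gadgets, each of which implements a permutation of the data qubits.
\end{theorem}

\begin{proof}
By Bene\v{s}'s theorem \cite{Ben64}, \(\pi\) is a product of \(2\ell-1\) permutations, each changing a single fixed address bit. Merge these into groups of \(\log s=\Theta(\log\log\log W)\) consecutive factors. It suffices to implement by one gadget a permutation that changes only \(\log s\) fixed bits. Such a permutation divides the data into registers of \(s\) qubits and applies an arbitrary permutation \(\sigma_j\) to register \(j\).

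Let \(J=k/s\) and \(\gamma=\gamma(J)\), and let \(n=\Theta(\lambda/\gamma)\) be a power of two. As zones, take address subcubes of size \(sn\) whose free bits include the \(\log s\) changing bits and the \(\log k\) bits inside a word. Every zone then consists of \(n\) registers, in the same positions. In each zone we perform a checked execution of \(U=\sigma_1\otimes\cdots\otimes\sigma_n\), using the same matrix \(A\) for all zones.

First consider the controlled operators \(U^\dagger Z_{c,i}U\). Let \(y\in\F^s\) be the ancillas of row \(c\), and let \(x_j\in\F^s\) be the content of register \(j\). Together these operators apply the phase
\[
        (-1)^{\langle y,\ \sum_{j\in c}\sigma_j(x_j)\rangle}.
\]
The registers in \(c\) contain \(sJ=k\) qubits, so this is a gate of the form in Proposition~\ref{prop:dense}. The rows of \(A\) form \(d\) partitions, so \(d\) applications of that proposition handle all rows. The \(X\)-checks are obtained by conjugating the data with Hadamard gates, which commute with \(U\). The controlled checks that follow \(U\) are, up to Hadamard gates, uniform sparse linear maps. Thus all the checks are reliable.

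To run \(U\) itself, group the registers into sets of \(b\) qubits and use Corollary~\ref{cor:ops}(b). At most \(s^b\le W^{1/5}\) different maps occur. By Lemma~\ref{lem:local}(c), more than a \(\gamma/4\)-fraction of the \(sn/b\) sets in a zone fail with probability at most
\[
        \bigl(4e\,2^{-b}/\gamma\bigr)^{\gamma sn/(4b)}\le2^{-\gamma sn/8}.
\]
Here we used \(\gamma=\lambda^{-O(1)}\) and \eqref{eq:params}. This is an exceptional event, and the result follows from Lemma~\ref{lem:checked}.
\end{proof}

\section{Universal computation}
\label{sec:universal}

A \emph{full \(CCZ\) layer} acts on three arrays of \(\Theta(W)\) data qubits and applies \(CCZ\) to their \(j\)-th qubits, for every \(j\). We first reduce an ideal layer to routing and full \(CCZ\) layers.

\begin{lemma}
\label{lem:layer}
Fix \(\Delta\). A layer of an ideal circuit of range \(R\) in dimension \(\Delta\) can be implemented by \(O(1)\) full \(CCZ\) layers and \(O(1+\log R/\log\log\log W)\) reliable gadgets. These gadgets only permute data qubits, apply Pauli and Hadamard gates, and add or discard unentangled ancillas.
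\end{lemma}

\begin{proof}
We may assume that \(R\) is a power of two and, at the cost of a constant factor in width, that the lattice is a torus whose side is a power of two and at least \(2R\). A word holds \(k\) consecutive points along the first axis.

A cyclic shift by \(R\) along an axis only renames words, unless the axis is the first one and \(R<k\). In that case we split every word into two long words, holding \(R\) and \(k-R\) data qubits, and merge neighboring pieces. Both operations are uniform.

Partition the torus into boxes of side \(2R\). Every gate lies inside a box after one of the \(2^\Delta\) shifts in \(\{0,R\}^\Delta\), so it suffices to treat gates inside boxes. Add three auxiliary copies of the lattice, in the state \(\ket0\). A permutation that preserves the union of the four copies of each box changes \(O(1+\log R)\) address bits, so Theorem~\ref{thm:routing} applies to it.

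For the \(CCZ\) gates, swap the three operands of each gate into a common site of the three auxiliary copies, apply a full \(CCZ\) layer, and swap back. For the Hadamard gates, swap the operands into an auxiliary copy, apply \(\Had\) to that whole copy, swap back, and discard the copy. A \(CNOT\) is a \(CCZ\) with one operand in \(\ket1\), conjugated by \(\Had\) on the target.
\end{proof}

\subsection{Geometrically local circuits}

In this subsection the time of classical processing is not counted. We raise the reliability of bare \(CCZ\) gates by nesting checked executions.

\begin{proposition}
\label{prop:logstar}
A full \(CCZ\) layer can be applied reliably by \(O(\log^*N)\) gadgets.
\end{proposition}

\begin{proof}
Let \(U\) be a tensor power of \(CCZ\), with registers of three qubits. Then \(U\) commutes with \(Z_{c,i}\), while \(U^\dagger X_{c,i}U\) is \(X_{c,i}\) times \(CZ\) gates on the other two qubits of the registers in \(c\). Apart from uniform operations covered by Corollary~\ref{cor:ops}(a), the controlled checks therefore need only the gates
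\[
        \Phi:\ket{y,x,x'}\longmapsto(-1)^{y\langle x,x'\rangle}\ket{y,x,x'},\qquad x,x'\in\F^J.
\]
We apply \(\Phi\) by teleporting \(y,x,x'\) into words of length \(\Theta(J)\) with the encodings of Lemma~\ref{lem:shared}, applying transversal \(CCZ\), and teleporting back. All the gates \(\Phi\) of a checked execution fit into \(3d\) rounds. By Lemma~\ref{lem:gadget}, the failed ones form a \(2^{-J}\)-local set in each zone.

Let \(J_t=\Theta(\lambda)\) be a large power of two with \(J_t\ge k\), and let \(J_{i-1}\) be the least power of two that is at least \(16\log J_i\). Stop at the first term below a large constant \(J^*\), and call this term \(J_1\). Then \(t=O(\log^*N)\), and \(J_1\ge16\log J^*\) is still large.

A \emph{unit of level \(0\)} is one \(CCZ\) gate, applied by teleporting its operands to bare qubits and back. A \emph{unit of level \(i\)} is a checked execution, with row weight \(J_i\), whose unreliable part consists of \(J_i^5\) units of level \(i-1\). By induction it has at most \(J_i^6\) registers, and hence at most \(J_i^6\) gates \(\Phi\) of its own. The zones are the units of level \(t\). All units of a level run in parallel, so there are \(O(t)\) gadgets. The ancillas number \(\sum_i6d/J_i=O(1)\) per register, and they wait in long words.

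Call a unit of level \(i\) \emph{bad} if one of its own gates \(\Phi\) fails, or if more than a \(\gamma(J_i)/4\)-fraction of its subunits are bad. At level \(0\), a unit is bad if one of its words fails. A bad unit causes errors only on its own qubits, so a unit that is not bad is correct by Lemma~\ref{lem:checked}.

We claim that, for \(i\ge1\), the bad units of level \(i\) in a zone are \(2^{-J_i/4}\)-local. The bad units of level \(i-1\) are \(J_i^{-4}\)-local. For \(i=1\) this follows from Lemma~\ref{lem:gadget}, and for \(i>1\) from the induction hypothesis. Since \(J_i\) is large, Lemma~\ref{lem:local}(c) shows that the units with too many bad subunits are local with parameter
\[
        \bigl(4eJ_i^{-4}/\gamma(J_i)\bigr)^{\gamma(J_i)J_i^5/4}\le2^{-J_i}.
\]
The units with a failed gate \(\Phi\) are \(J_i^62^{-J_i}\)-local. Lemma~\ref{lem:local}(a) gives the claim. In particular, a bad unit of level \(t\) is an exceptional event.
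\end{proof}

\begin{theorem}[Circuits of bounded range]
\label{thm:local}
For every fixed \(\Delta\) there is \(p_0>0\) such that the following holds under \eqref{eq:regime}. Every ideal circuit of range \(R\) in dimension \(\Delta\) can be simulated within total variation distance \(\varepsilon\), under local stochastic noise of rate at most \(p_0\), with \(O(W)\) qubits and quantum depth
\[
        O\!\left(D\left(\log^*N+\frac{\log R}{\log\log\log W}\right)\right).
\]
\end{theorem}

\begin{proof}
Prepare the encoded state \(\ket0^{\otimes W}\) by (E1). Implement each layer by Lemma~\ref{lem:layer} and Proposition~\ref{prop:logstar}, and measure by (E3). By Lemma~\ref{lem:gadget}, the output of each gadget is a valid input for the next. The gadgets have bounded length and use descriptions of bounded weight, so one constant \(p_0\) serves for all of them. The exceptional events have total probability at most \(N^{-2}\le\varepsilon\).
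\end{proof}

\subsection{General circuits, with classical time included}

We now charge one time step for every layer of classical gates, and the qubits remain noisy while they wait. We cannot afford to wait for the decoders after each routing gadget. Instead we postpone the corrections, which is possible because these gadgets contain only Clifford gates.

\begin{theorem}[Main theorem]
\label{thm:main}
There is \(p_0>0\) such that the following holds under \eqref{eq:regime}. Every ideal circuit can be simulated within total variation distance \(\varepsilon\), under local stochastic noise of rate at most \(p_0\), with \(O(W)\) qubits in time
\[
        O\!\left(D\,\frac{\log N}{\log\log\log N}\right),
\]
including the depth of all classical processing.
\end{theorem}

Given the codes of Theorems~\ref{thm:LLHL} and~\ref{thm:HL} of length \(O(\lambda)\), the physical circuits of both simulation theorems can be constructed in randomized time \(N^{O(1)}\).

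\begin{proof}
We use Lemma~\ref{lem:layer} with \(\Delta=1\) and \(R=W\). Since \(\lambda\ge\log W\), this takes \(O(\lambda/\log\log\lambda)\) gadgets per ideal layer.

\emph{Full \(CCZ\) layers.}
We use a method that involves only long words. Take a triple from Theorem~\ref{thm:HL} of length \(\Theta(\lambda)\) and at least \(k\), with yield \(r=\lambda^{\Omega(1)}\). We may assume \(r\le k\). To every three corresponding data words attach three auxiliary words in these codes, with their full logical spaces, in the logical zero state.

Divide the \(k\) positions into bands of size at most \(r\). Let \(x^{(1)},x^{(2)},x^{(3)}\) be the contents of a band in the three data words. Add the label of \(\sum_ix_i^{(h)}u_i^{(h)}\) to auxiliary word \(h\), handling \(\lfloor\log k\rfloor\) indices \(i\) at a time. Each such addition is uniform, and it is sparse by Lemma~\ref{lem:table}. Apply transversal \(CCZ\) to the auxiliary words, and undo the additions. By Definition~\ref{def:ccz}, this applies \(CCZ\) at every position of the band. Altogether we use \(O(\lambda/\log\lambda)\) gadgets and \(O(\lambda/r)\) physical \(CCZ\) layers, which are placed between gadgets.

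\emph{Postponing the corrections.}
The physical \(CCZ\) layers divide the simulation into \emph{stretches} of \(O(\lambda)\) gadgets. A stretch is a Clifford circuit with measurements and Pauli corrections. We run it without the corrections. At its end we compute their total effect, which is a Pauli operator, and apply it. We must bound the depth of this computation and protect the data in the meantime.

Consider one gadget. Its classical computation, including the propagation of omitted corrections to later outcomes, has \(O(1)\) stages. Each stage is a linear map on \(\lambda^{O(1)}\) bits, the computation of Proposition~\ref{prop:factory}, or a decoder. The decoders of Theorem~\ref{thm:HL}(i) and Lemma~\ref{lem:expander} have depth \((\log\lambda)^{O(1)}\). The only other decoder is the one in Proposition~\ref{prop:dense}. It has \(O(\lambda/b)\) input bits, so a lookup table gives depth \(O(\lambda/b)=O(\lambda/\log\lambda)\). Thus the depth is \(O(\lambda/\log\lambda)\) for a routing gadget and \((\log\lambda)^{O(1)}\) for any other gadget.

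These computations can be done for all gadgets of a stretch in parallel. Indeed, the output words of gadget \(j\) are the second halves of resource states. The corrections omitted on them are an operator \(F_j\) from Proposition~\ref{prop:factory}, which depends only on the outcomes of that preparation, and a logical Pauli operator. A logical Pauli operator takes a valid input of gadget \(j+1\) to another valid input. We may therefore run the classical computation of gadget \(j+1\) as if \(F_j\) were the only correction omitted on its input. This determines a logical Pauli operator \(P_{j+1}\) such that, up to \(F_{j+1}\), the gadget has applied its intended operation followed by \(P_{j+1}\).

It remains to move all the \(P_j\) through the later logical operations of the stretch. By Lemma~\ref{lem:layer}, these only permute qubits or act on single qubits, except for the additions at the two ends of the stretch. The additions act within fixed groups of \(O(\lambda)\) qubits. Hence each bit of the total correction is a parity of \(\lambda^{O(1)}\) known bits, and is computed in depth \(O(\log\lambda)\).

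Only \(O(1)\) stretches per ideal layer contain routing gadgets. The waiting time per ideal layer is therefore
\[
        O(\lambda/\log\lambda)+O(\lambda/r)\cdot(\log\lambda)^{O(1)}=O(\lambda/\log\lambda).
\]

\emph{Waiting.}
At the end of a stretch all words are long and use the codes of Theorem~\ref{thm:HL}. Such a word, of length \(n\), carries the unknown correction and a Pauli error \(e_0\) of weight at most \(\delta'n\). Measure its checks once and store the result. In every later round, measure the checks again, add the stored result, and apply the correction given by Theorem~\ref{thm:HL}(ii). This use of a stored syndrome follows \cite{HL26}.

The syndrome of the unknown correction cancels in the sum, and we regard \(He_0\) as part of the measurement error. Outside exceptional events, every round has at most \(\delta'n\) faults. The error \(e_t\) after round \(t\) then satisfies \(\|e_{t+1}\|\le\frac12\|e_t\|+O(\delta'n)\), so its weight modulo stabilizers remains \(O(\delta'n)\). For small \(\delta'\), the relative weight is still below \(\delta/2\) after the total correction and the transversal \(CCZ\) are applied. The next gadget therefore receives a valid input.

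Correctness now follows as in Theorem~\ref{thm:local}. The time per ideal layer is \(O(\lambda/\log\log\lambda)\), as claimed.
\end{proof}

\section{Discussion and open problems}
\label{sec:discussion}

The logarithmic overhead of earlier schemes is not a fundamental limit. Codes with sparse checks and transversal \(CCZ\) play two roles in our proof. They supply the non-Clifford gates, and they protect the description of a circuit's wiring along with its data. The results are asymptotic: we have not optimized any constants, and the threshold given by the proof is extremely small.

We do not obtain constant time overhead, and the main open question is the true cost of routing. Our saving is \(\log s\), where \(s\) is the number of arbitrary parities per word that Proposition~\ref{prop:dense} computes at constant cost. The table of size \(2^s\) has to fit into a short word, which limits \(s\) to \(O(\log\log W)\). Can all permutations be routed with overhead \((\log W)^{1-\Omega(1)}\)?

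Two further questions concern the model and the local case. Our scheme relies on noiseless classical computation, and we do not know whether sublogarithmic overhead is possible without it. For geometrically local circuits, the factor \(\log^*N\) comes only from Proposition~\ref{prop:logstar}. It would disappear given a triple of linear yield whose encodings are good in the basis of Definition~\ref{def:ccz}.

\appendix

\section{Proof of Proposition \ref{prop:factory}}
\label{app:factory}

We obtain many copies of \(\ket{\ker H}\) from one state of the same kind whose size is a small fraction of their total size. That state is prepared recursively, under the protection of a code of constant size. The geometric recursion follows Spielman \cite{Spi96}, and the stronger protection of its deeper levels follows \cite{GG26}. The decoder is a version of small-set flip \cite{LTZ15}, analyzed by the method of \cite{FGL18}.

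\subsection{Reading noisy syndromes}

Fix a constant \(J\), and take \(A\in\F^{m\times n}\) from Lemma~\ref{lem:expander}, with \(n=\Theta(\lambda)\) sufficiently large and \(m=dn/J\). Put \(K=n^2\) and \(K'=2mn=2dK/J\). Viewing vectors as matrices, define \(\partial_0:\F^K\to\F^{K'}\) and \(\partial_1:\F^{K'}\to\F^{m\times m}\) by
\[
        \partial_0x=(Ax,\ xA^{\mathsf T}),\qquad
        \partial_1(g',g'')=g'A^{\mathsf T}+Ag''.
\]
Then \(\partial_1\partial_0=0\). We identify binary vectors with their supports.

Let \(A_i\) be the support of column \(i\) of \(A\). The image under \(\partial_0\) of the \emph{cell} \((i,j)\in[n]^2\) is \((A_i\times\{j\})\sqcup(\{i\}\times A_j)\). A \emph{flip} is a nonempty subset \(f\) of such an image, with \(|f|\le d\). Its syndrome \(\partial_1f\) lies in the \emph{grid} \(A_i\times A_j\). If \(f\) has \(a\) and \(a'\) elements in the two parts, then
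\begin{equation}
        |\partial_1f|=d|f|-2aa'\ge d|f|/2 .
        \label{eq:flip}
\end{equation}
The flip is \emph{\(\theta\)-good} for a syndrome \(\sigma\) if \(|\partial_1f\cap\sigma|\ge\theta|\partial_1f|\). A vector \(g\in\F^{K'}\) is \emph{reduced} if adding the image of a single cell cannot decrease its weight.

\begin{lemma}
\label{lem:flip}
Let \(|g|\le\gamma n\) and \(\sigma=\partial_1g\).
\begin{enumerate}[label=(\alph*)]
\item If \(g\) is reduced and nonzero, then it contains a flip that is \(0.9\)-good for \(\sigma\).
\item The syndromes of the flips that are \(\frac23\)-good for \(\sigma\) cover at least \(|\sigma|/6\) elements of \(\sigma\).
\item If \(\sigma=0\), then \(g=\partial_0e\) with \(|e|\le|g|/(d-4)\). Moreover, every cell of \(e\) is joined to \(g\) by a chain of overlapping images of cells of \(e\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write \(g=(g',g'')\), and assume by symmetry that \(g'\ne0\). By Lemma~\ref{lem:expander}, among the indices of nonzero columns of \(g'\) there is an index \(j\) with a set \(T_j\subseteq A_j\) of at least \(d-4\) rows that meet no other such index. Let \(I\) be the set of those \(i\) for which \(g''_{i,c'}=1\) for some \(c'\in T_j\).

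If \(I\) is empty, let \(f\) be one element \((c,j)\) of \(g'\). Then \(\sigma\) contains \(\{c\}\times T_j\), and \(f\) is \(0.9\)-good. Otherwise, choose \(i\in I\) with a set \(T_i'\subseteq A_i\) of at least \(d-4\) rows that meet no other element of \(I\). Let \(f\) be the restriction of \(g\) to \((T_i'\times\{j\})\sqcup(\{i\}\times T_j)\). It is nonzero, and \(|f|\le d\) because \(g\) is reduced. At \((c,c')\in T_i'\times T_j\), both \(\sigma\) and \(\partial_1f\) equal \(g'_{c,j}+g''_{i,c'}\). Outside \(T_i'\times T_j\), the syndrome \(\partial_1f\) has at most \(4|f|\le0.1|\partial_1f|\) elements, by \eqref{eq:flip}.

(b) Alternately reduce \(g\) and remove the flip given by (a), until nothing is left. This gives flips \(f_1,\ldots,f_t\) whose syndromes cover \(\sigma\). Flip \(f_l\) decreases the weight of the current syndrome by at least \(0.8|\partial_1f_l|\), so \(\sum_l|\partial_1f_l|\le\frac54|\sigma|\). The flips that are not \(\frac23\)-good for \(\sigma\) therefore cover at most \(\frac56|\sigma|\) elements of \(\sigma\).

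(c) No flip is good for the zero syndrome. By (a), reducing \(g\) one cell at a time ends at zero, so \(g=\partial_0e\) with \(|e|\le|g|\le\gamma n\). The cells not joined to \(g\) by a chain have images summing to zero, and we delete them. Applying Lemma~\ref{lem:expander} to each column of \(e\) gives \(|g|\ge|Ae|\ge(d-4)|e|\).
\end{proof}

Let \(H\) have \(S\le N^{O(1)}\) columns and bounded weight. It acts on \(S\)-tuples of vectors. The maps \(\partial_0,\partial_1\) act on each member of a tuple, and thus commute with \(H\). Define
\[
        \mathcal R(H)=\{\rho\in(\F^{K'})^S:\partial_1\rho=0,\ H\rho=0\}.
\]

\begin{lemma}
\label{lem:readout}
Let \(x\in(\F^K)^S\) and \(\rho\in\mathcal R(H)\). Suppose that we are given
\[
        y=\rho+\partial_0x+g,\qquad z=Hx+h,
\]
where \(g\) and \(h\) are \(q\)-local and \(q\) is below a small constant. Then a classical circuit of depth \(O(\log^2n)\) computes \(\rho+\partial_0(x+e)\) and \(H(x+e)\), where \(e\) depends only on \(g\) and is \(O(q)\)-local.
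\end{lemma}

\begin{proof}
Compute \(\sigma=\partial_1y=\partial_1g\). In each of \(O(\log n)\) rounds, add to \(y\) a maximal family of \(\frac23\)-good flips with disjoint syndromes, and update \(\sigma\). Such a family is found in constant depth, by going through a fixed coloring of the flips.

Call two coordinates of \(y\) adjacent if their syndromes meet a common grid. This graph has bounded degree, and every flip is connected in it. Let \(Y\) be a connected component of the union of \(g\) and all applied flips. A flip applied in \(Y\) sees only the syndrome that comes from \(Y\). By \eqref{eq:flip}, it decreases the weight of that syndrome by at least \(d|f|/6\). The initial weight is at most \(d|g\cap Y|\), so
\[
        |Y|\le7|g\cap Y|.
\]
There are \(2^{O(t)}\) connected sets of size \(t\) through a given vertex. Hence a component with \(|Y|>\gamma n\) exists with probability at most \(N^{O(1)}2^{-\Omega(n)}\), and this is an exceptional event.

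Lemma~\ref{lem:flip}(b) now applies to the remaining error in \(Y\), in every round. By maximality, the syndrome of each flip that it provides meets the syndrome of an applied flip, and that applied flip lies in \(Y\). Thus the syndrome weight in \(Y\) falls by a constant factor per round, and it reaches zero. By Lemma~\ref{lem:flip}(c), the remaining error in \(Y\) is \(\partial_0e_Y\), where \(|e_Y|\le|g\cap Y|\). With \(e=\sum_Ye_Y\), we have computed \(y'=\rho+\partial_0(x+e)\).

To see that \(e\) is local, add the cells to the graph. Join each cell to the coordinates in its image and to the cells whose images overlap its own. Each \(Y\cup e_Y\) is then connected. Suppose that \(T\subseteq e\), and take the union of the sets \(Y\cup e_Y\) that meet \(T\). It contains some number \(t\ge|T|\) of elements of \(g\), it has size at most \(8t\), and all its components meet \(T\). For a constant \(C\), there are at most \(C^t\) choices for this union together with these \(t\) elements. Hence
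\[
        \Pr[T\subseteq e]\le\sum_{t\ge|T|}(Cq)^t\le(2Cq)^{|T|}.
\]

Finally, \(\partial_0z+Hy'=\partial_0(h+He)\). Its first part gives the image under \(A\) of every column of every matrix in the tuple \(h+He\). By Lemma~\ref{lem:local}, all these columns have weight at most \(\gamma n/4\), outside an exceptional event. We recover \(h+He\) by Lemma~\ref{lem:expander} and add it to \(z\).
\end{proof}

\subsection{Kernel states}

A \emph{stabilizer circuit} consists of preparations, Clifford gates, measurements, and Pauli corrections. Its size is its number of locations. We use two standard transformations.

\emph{Flattening} \cite{GC99}. Prepare the Choi states of all locations at once, join them by Bell measurements along the wires, and move all Pauli corrections to the end. The new circuit has depth bounded by an absolute constant, and its size grows by an absolute constant factor. Its \(p\)-local Pauli faults act as \(O(p)\)-local Pauli faults of the original circuit.

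\emph{Protection} \cite{AGP06,AC07}. Simulate a flattened circuit with five levels of the concatenated Bacon--Shor code, whose gadgets need no postselection, and unencode each output qubit. The result is a stabilizer circuit whose size and depth grow by an absolute constant factor \(c\). By the level-reduction theorem, its \(p\)-local Pauli faults act as \((cp)^{32}\)-local Pauli faults of the original circuit, followed by \(cp\)-local Pauli errors on the outputs.

For circuits of constant depth, both transformations add only a constant to the classical depth.

\begin{lemma}
\label{lem:kernel}
Proposition~\ref{prop:factory} holds when \(V=\ker H\).
\end{lemma}

\begin{proof}
We may assume \(w\ge d+3\). Let \(J\ge w\) be a large constant. Consider all matrices \(H\) with column weight at most \(w\) and row weight at most \(2J\). By induction on \(\ell\), we construct a flattened circuit \(\mathcal C_\ell(H)\) that prepares \(K^\ell\) copies of \(\ket{\ker H}\).

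\emph{Construction.}
The circuit \(\mathcal C_0(H)\) prepares \(\ket+^{\otimes S}\), measures the rows of \(H\), and corrects the outcome.

For \(\ell\ge1\), replace each variable of \(H\) by a chain of \(w\) equal variables, using a different member of the chain in each row. The new matrix \(H'\) has \(wS\) columns, of weight at most \(3\). The state \(\ket{\ker H}\) is obtained from \(\ket{\ker H'}\) by measuring the extra variables in the \(X\)-basis and applying \(Z\) corrections. The space \(\mathcal R(H')\) is the kernel of a matrix \(H''\) with \(wSK'\) columns, column weight at most \(d+3\), and row weight at most \(2J\).

Run the protected version of \(\mathcal C_{\ell-1}(H'')\). For each of its \(K^{\ell-1}\) outputs, prepare a register \(x\in(\F^K)^{wS}\) in the uniform superposition, and use \(CNOT\) gates to form
\[
        \sum_x\ \sum_{\rho\in\mathcal R(H')}\ket x\,\ket{\rho+\partial_0x}\,\ket{H'x}.
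\]
Measure the last two registers. If \(H'x=H'x'\), then \(\partial_0(x+x')\in\mathcal R(H')\). Hence the second register reveals nothing about \(x\) beyond \(H'x\), and the first register is left in a uniform superposition over a coset of \((\ker H')^K\).

Compute \(H'(x+e)\) by Lemma~\ref{lem:readout}. Solve \(H'x_0=H'(x+e)\), and add \(x_0\) to the first register by \(X\) gates. This gives \(K\) copies of \(\ket{\ker H'}\) with \(X\)-error \(e\). Remove the extra variables, and flatten the whole circuit.

\emph{Size.}
Let \(a_\ell K^\ell S\) bound the size of \(\mathcal C_\ell(H)\). Since \(K'=2dK/J\), we may take
\[
        a_\ell=c'\,\frac{2dw}{J}\,a_{\ell-1}+O(1),
\]
where \(c'\) is an absolute constant and the additive term depends only on \(J\) and \(w\). Choose \(J\ge4c'dw\). Then \(a_\ell=O(1)\).

\emph{Errors.}
We claim that there are constants \(\eta,p_0>0\) such that, for all \(\ell\) and all \(p\le p_0\), the error in each copy is \(p^\eta\)-local. For \(\ell=0\) we count any fault as an exceptional event.

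For \(\ell\ge1\) and small \(p\), the circuit \(\mathcal C_{\ell-1}(H'')\) runs with \(p^{16}\)-local faults. By induction and Lemma~\ref{lem:local}(a), each copy of \(\ket{\mathcal R(H')}\) has a \(q_1\)-local error, where \(q_1=2p^{8\eta}\). The other faults occur in a circuit of constant depth. Their effects are \(q_1\)-local too, if \(\eta\) is small enough in terms of \(J\) and \(w\).

An \(X\)-fault on the register \(x\) can be moved back to the preparation of \(\ket+\), where it acts trivially. Thus all \(X\)-errors amount to errors \(g\) and \(h\) in the two outcomes. These are \(2\sqrt{q_1}\)-local, so \(e\) is \(O(\sqrt{q_1})\)-local.

A \(Z\)-error on a qubit of \(\rho_i\) spreads only to \(x_i\), and therefore to at most one qubit of each of the \(K\) copies. A given output qubit can be reached from at most \(2dw\) such qubits. So the \(Z\)-errors in a single copy, including those from the other faults, are \(O(\sqrt{q_1})\)-local. The whole error in that copy is local with parameter
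\[
        O(q_1^{1/4})=O(p^{2\eta})\le p^\eta ,
\]
which proves the claim.

Now take \(\ell=\lceil\log\lambda\rceil\), so that \(B=K^\ell=2^{O(\log^2\lambda)}\). The innermost circuit runs at noise rate \(p^{16^\ell}\le2^{-\lambda^4}\), so a fault in it is indeed exceptional.

The construction respects the block-diagonal structure of \(H\), and the blocks at every level have size \(2^{O(\log^2\lambda)}\). The solution \(x_0\) is a fixed linear function of the syndrome in each block. Each level therefore adds \(O(\log^2\lambda)\) to the classical depth, for a total of \(O(\log^3\lambda)\).
\end{proof}

\subsection{General states}

\begin{proof}[Proof of Proposition~\ref{prop:factory}]
Let \(V=(\ker H)|_O\). Define \(\partial_0\) and \(\partial_1\) anew, with \(J=2d\), so that \(m=n/2\). The code \(C=\ker\partial_0=\ker A\otimes\ker A\) has dimension at least \(K/4\). Let \(I\subseteq[n]^2\) be an information set of \(C\), and consider the map
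\[
        G:(\F^K)^S\ni x\longmapsto(x|_{O\times I},\ \partial_0x,\ Hx).
\]
Its matrix has bounded weight and \(O(KS)\) rows, and it is block diagonal with blocks of size \(\lambda^{O(1)}\). The state \(\ket{\im G}\) is the Hadamard transform of \(\ket{\ker G^{\mathsf T}}\). By Lemma~\ref{lem:kernel}, we can prepare \(B_0=2^{O(\log^2\lambda)}\) copies of it, each with a \(q'\)-local error, for any constant \(q'>0\).

In each copy, measure the last two registers. The first register collapses to a uniform superposition over a coset of
\[
        (\ker H\otimes C)|_{O\times I}=V^I.
\]
Lemma~\ref{lem:readout}, with \(\rho=0\), gives \(\partial_0(x+e)\) and \(H(x+e)\). Choose \(x_0\) with these same two images, and add \(x_0|_{O\times I}\) to the first register. Since \(x+e+x_0\in\ker H\otimes C\), the result is \(\ket V^{\otimes|I|}\), up to the \(X\)-error \(e|_{O\times I}\) and the errors on the first register itself. For small \(q'\) and \(p\), the total error is \(q\)-local.

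We obtain \(B=B_0|I|\) copies with \(O(B_0KS)=O(BS)\) qubits in constant depth. Moving all Pauli corrections to the end completes the proof.
\end{proof}

\end{document}
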